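\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\md}[1]{\,({\rm mod}\ #1)}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[A Motohashi formula for ${\rm GL}(4)$ cusp forms]{A Motohashi formula for ${\rm GL}(4)$ cusp forms with applications to $L$-functions}
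\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fourth moment of Dirichlet $L$-functions has an exact spectral expansion, which comes from a $\GL(2)\times\GL(2)$ shifted convolution problem. We show that such an expansion persists when the fourth power is replaced by the $L$-function of a cusp form on $\GL(4)$, although the coefficients no longer factor. We deduce that $\GL(4)$ Hecke eigenvalues twisted by Kloosterman sums have square-root cancellation at the self-dual length, for each prime power modulus and up to the Ramanujan conjecture on $\GL(2)$. As an application we bound a first moment of twisted $\GL(4)$ $L$-functions to a single modulus. The bounds are unconditional, and for every modulus coprime to the conductor they are stronger than what the Lindel\"of hypothesis gives.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Shifted convolution sums and Kloosterman twists}
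The binary additive divisor sum
$$\sum_n \tau(n)\tau(n+h)V(n/x)$$
is one of the few correlation sums for which an exact formula is known. After a main term is removed, it is a superposition of the Hecke eigenvalues $\lambda_f(h)$ of $\GL(2)$ automorphic forms $f$. This was made explicit by Motohashi \cite{Mo1}, and there is an analogue for coefficients of $\GL(2)$ cusp forms \cite{BH}.

If the rank of one factor is raised, much less is known. For $\GL(3)\times\GL(2)$ there are power savings, due to Munshi \cite{Mu} for two cusp forms and to Blomer and Li \cite{BL} for a cusp form and the divisor function; see also \cite{HL}. For two divisor functions of arbitrary order, Walsh \cite{Wa} has recently obtained the leading term.

\medskip

There is a second way to raise the rank. Let $\tau_4=\tau\ast\tau$, and let $S(m,n;c)$ be the Kloosterman sum. Voronoi summation in one of the two factors turns
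\begin{equation}\label{tau4}
\sum_n \tau_4(n)S(n,1;c)V(n/c^2)
\end{equation}
essentially into a weighted sum of $\tau(m)\tau(n)$ over $m\equiv\pm n\md c$. So \eqref{tau4} is a form of the additive divisor problem, and it is the form that governs the fourth moment of Dirichlet $L$-functions modulo $c$. Now $\tau_4$ is the coefficient of an Eisenstein series on $\GL(4)$, and we may replace it by the coefficient $A(n)$ of a cusp form:
\begin{equation}\label{cusp}
\sum_n A(n)S(n,1;c)V(n/c^2).
\end{equation}

Here no factor can be opened, and the shifted convolution has disappeared. The length $c^2$ is the square root of the conductor, so the $\GL(4)$ Voronoi formula \cite{MZ} returns a sum of the same shape and length. Weil's bound gives $O(c^{5/2+\varepsilon})$, and the Lindel\"of hypothesis for the twisted $L$-functions gives $O(c^{2+\varepsilon})$. For general algebraic twists of $\GL(2)$ and $\GL(3)$ forms at the corresponding length, the methods of \cite{FKM,KLMS} save a small power over the trivial bound. We show that for \eqref{cusp} one can go beyond the Lindel\"of bound.

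Throughout, $\pi$ is a cuspidal automorphic representation of $\GL_4(\mathbb{A}_\Q)$ of conductor $N$, normalized to have central character of finite order, and $L(s,\pi)=\sum A(n)n^{-s}$. We denote by $\theta\leq 7/64$ an admissible exponent towards the Ramanujan conjecture on $\GL(2)$, see \cite[Appendix 2]{Ki}.

\begin{theorem}\label{thm1}
Let $V$ be smooth with compact support in $(0,\infty)$, and let $(c,N)=1$. Then
$$\sum_n A(n)S(\pm n,1;c)V\Big(\frac{n}{c^2}\Big)\ll_{\pi,V}c^{9/5}.$$
If $c$ is a prime power, the sum is $O_{\pi,V,\varepsilon}(c^{3/2+\theta+\varepsilon})$ for every $\varepsilon>0$.
\end{theorem}

The exponent $3/2$ is that of square-root cancellation. We assume neither temperedness nor self-duality. The theorem applies in particular to cuspidal symmetric cubes and to cuspidal $\GL(2)\times\GL(2)$ Rankin--Selberg products.

The $\GL(2)$ exponent $\theta$ appears because the spectral structure of the additive divisor problem survives. For simplicity we state this in level one. Let $A(n,m)=A(|n|,m,1)$ denote the Fourier coefficients of $\pi$, so that $A(n)=A(n,1)$.

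\begin{theorem}\label{thm2}
Let $N=1$, let $V$ be smooth with compact support in $\R^\times$, and put
$$\cK(c)=\sum_{mr=c}\sum_{n\neq0}\frac{A(n,m)}{|n|^{1/2}}S(n,1;r)V\Big(\frac{n}{r^2}\Big).$$
There are coefficients $\rho(f)$ and $\rho(t)$, independent of $c$, such that for all $c\geq1$
\begin{equation}\label{spectral}
\cK(c)=c^{1/2}\Big(\sum_f\rho(f)\lambda_f(c)+\int_0^\infty\rho(t)\sum_{de=c}\Big(\frac de\Big)^{it}dt\Big).
\end{equation}
Here $f$ runs over the holomorphic and Maass Hecke eigencuspforms for $\SL_2(\Z)$, with spectral parameters $t_f$, and for every $B>0$
$$\sum_f|\rho(f)|(1+|t_f|)^B+\int_0^\infty|\rho(t)|(1+t)^Bdt<\infty.$$
Moreover, if $\omega$ is smooth with compact support in $(0,\infty)$, then
\begin{equation}\label{wilton}
\sum_c\cK(c)e(cx)\omega(c/C)\ll_{\pi,V,\omega}C
\end{equation}
uniformly in $x\in\R$. Finally, unless $\cK$ vanishes identically,
\begin{equation}\label{meansq}
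\sum_{c\leq C}|\cK(c)|^2\asymp_{\pi,V}C^2\qquad(C\to\infty).
\end{equation}
\end{theorem}

We have $\cK(1)=V(1)$ if $V$ is supported in $(0,2)$. Thus \eqref{meansq} shows that $c^{1/2}$ is the true order of $\cK(c)$ in mean square, and \eqref{wilton} gives a further square-root saving in the sum over the modulus.

The proofs use neither a delta symbol nor a summation formula. We take a Fourier coefficient of a cusp form in $\pi$ along the unipotent radical of the $(2,2)$ parabolic. Its stabilizer is a copy of $\GL(2)$, so it is an automorphic function on $\GL(2)$. This is the Shalika coefficient. Jacquet and Shalika \cite{JS2} unfolded its \emph{constant} term to obtain the exterior square $L$-function, and we borrow their exchange of root subgroups. The point of this paper is that its \emph{non-constant} Fourier coefficients are the sums $\cK(c)$, with the modulus $c$ as the frequency.

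\subsection{An application}
For a primitive character $\chi$ modulo $q$ let $\epsilon(\chi)=q^{-1/2}\sum_{h\md q}\chi(h)e(h/q)$. If $N=1$, the quantity
$$\overline{\epsilon(\chi)}^{\,2}q^{2it}L(1/2+it,\pi\times\chi)$$
is real up to a phase that depends only on $t$ and the parity of $\chi$, so it is essentially Hardy's function. With $L(s,\chi)^4$ in place of $L(s,\pi\times\chi)$ it equals $|L(1/2+it,\chi)|^4$, up to such a phase. The following is therefore the cuspidal analogue of the twisted fourth moment.

\begin{theorem}\label{thm3}
Let $V$ be smooth with compact support in $(0,\infty)$ and Mellin transform $\widetilde V$. For coprime $a,b\geq1$ and $(q,abN)=1$ put
$$M(q;a,b)=\sum_{\substack{\chi\md q\\ \chi\ {\rm primitive,\ even}}}\overline{\epsilon(\chi)}^{\,2}\chi(a)\overline{\chi}(b)\int_\R L(\tfrac12+it,\pi\times\chi)\Big(\frac{q^2b}{a}\Big)^{it}\widetilde V(it)\,dt.$$
Then
$$M(q;a,b)\ll_{\pi,V}ab\,q^{4/5}.$$
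If $q$ is a prime power, then $M(q;a,b)\ll_{\pi,V,\varepsilon}ab\,q^{1/2+\theta+\varepsilon}$, and for $H\geq 1$
$$\sum_{\substack{ab\leq H\\(a,b)=(ab,q)=1}}|M(q;a,b)|^2\ll_{\pi,V,\varepsilon}(qH)^{\varepsilon}H^2q^{1+2\theta}.$$
\end{theorem}

The same bounds hold for odd characters. The family has about $q$ members of conductor about $q^4$. The large sieve gives $M(q;1,1)\ll q^{3/2+\varepsilon}$, and the Lindel\"of hypothesis gives $q^{1+\varepsilon}$.

The closest precedents are Motohashi's formula \cite{Mo2} and its version for Dirichlet characters by Blomer, Humphries, Khan and Milinovich \cite{BHKM}. The idea of deriving such identities from two expansions of one period is due to Reznikov and to Michel and Venkatesh \cite[Section 4.5]{MV}. Kwan \cite{Kw} and Wu \cite{Wu} have treated degree four $L$-functions that factor as $3+1$. For cusp forms on $\GL(4)$, Blomer, Li and Miller \cite{BLM} transformed an average of \eqref{cusp} over $c$ in their $\GL(4)\times\GL(2)$ reciprocity formula. Radziwi\l\l{} and Yang \cite{RY} proved the non-vanishing of central twisted values by averaging over the modulus, as Luo \cite{Lu} and Blomer and Li \cite{BL} did for $\GL(3)$.

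We stress what is not proved here. The direct $\GL(4)$ analogues of the theorems in \cite{BL} would be power savings for $\sum A(n)\tau(n+1)$ and for the unweighted first moment at the central point. We have not been able to obtain either. The Gauss sums and the $t$-integral, which has essentially bounded length, are both needed for Theorem~\ref{thm3}.

\section{Preparation}

Implied constants may depend on $\pi$, on the fixed weight functions and on $\varepsilon$, whose value may vary. The letter $\kappa$ denotes a positive rational number $a/b$ in lowest terms, and $H(\kappa)=ab$ is its height. If $(ab,r)=1$, we also regard $\kappa$ as the class $a\bar b$ modulo $r$. Unless stated otherwise, $V\in C_c^\infty(\R^\times)$.

\subsection{Cusp forms on $\GL(4)$}
We write $x_{ij}(t)=I+tE_{ij}$, and $U_n$ for the upper triangular unipotent subgroup of $\GL_n$. Let $w$ be $\sm{0}{-1}{1}{0}$, placed in the upper left corner of $\GL_4$.

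Let $W$ be a smooth vector in the Whittaker model of $\pi_\infty$ for the character $e(u_{12}+u_{23}+u_{34})$. Take its product with the newvectors \cite{JPS} at the finite places, and let $\Phi$ be the restriction to $\GL_4(\R)$ of the resulting cusp form. Then $\Phi$ is invariant under positive scalars, and it is left invariant under all matrices in $\GL_4(\Z)$ with last row $\equiv(0,0,0,1)\md N$. It is bounded, and so are all its right derivatives. For $m\geq1$ and $n\neq0$ we have
\begin{equation}\label{whit}
\int_{U_4(\Z)\backslash U_4(\R)}\Phi(ug)e(-nu_{12}-mu_{23}-u_{34})\,du=\frac{A(n,m)}{|n|^{3/2}m^2}W(\diag(nm,m,1,1)g).
\end{equation}
For $n=0$ the integral vanishes by cuspidality. The function $A(n,m)$ is even in $n$ and multiplicative. We have $A(n,1)=A(n)$ for all $n\geq 1$; for the ramified primes see \cite{Ma}.

Fix $\eta\in C_c^\infty(\R)$ with $\int\eta=1$.

\begin{lemma}\label{vector}
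Let $V\in C_c^\infty(\R^\times)$, and let $\omega$ be a smooth function on $\R$ with compact support in $(0,\infty)$. One can choose $W$ such that
\begin{equation}\label{Wchoice}
W\big(\diag(\lambda\alpha,\lambda,1,1)\,w\,x_{12}(u)x_{32}(z)\big)=\lambda\omega(\lambda)\,|\alpha|V(\alpha)\,\eta(u)e(u)\,\eta(z)
\end{equation}
for all $\alpha,\lambda\in\R^\times$ and $u,z\in\R$.
\end{lemma}

\begin{proof}
By the theory of the Kirillov model (\cite[Proposition 5]{Ja}, see also \cite{Ke}), every smooth function on $\GL_3(\R)$ that transforms on the left under $U_3(\R)$ by $e(u_{12}+u_{23})$ and has compact support modulo $U_3(\R)$ is the restriction of some $W$. The matrix in \eqref{Wchoice} is the element
$$\begin{pmatrix}0&-\lambda\alpha&0\\ \lambda&\lambda u&0\\0&z&1\end{pmatrix}$$
of $\GL_3(\R)$. Here $z$ is an entry of the last row, $\lambda$ and $\lambda u$ are minors of the last two rows, and $\lambda^2\alpha$ is the determinant. These are smooth functions on $U_3(\R)\backslash\GL_3(\R)$. Hence $(\alpha,\lambda,u,z)$ parametrizes a closed submanifold of the open set on which the first of these minors is non-zero. A compactly supported smooth section over this submanifold extends to a compactly supported smooth section over the open set.
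\end{proof}

\subsection{Bounds for Hecke eigenvalues}
Let $p\nmid N$, and order the Satake parameters so that $|\alpha_1|\geq\dots\geq|\alpha_4|$. Their product has absolute value one. The Jacquet--Shalika bound \cite{JS1}, applied to $\pi$, to its contragredient and to Kim's exterior square lift \cite{Ki}, gives
$$|\alpha_1|,\ |\alpha_1\alpha_2|,\ |\alpha_1\alpha_2\alpha_3|\leq p^{1/2}.$$
Let $s_\mu$ be the Schur polynomials in the $\alpha_j$. Then $A(p^l,p^i)=s_{(l+i,i)}$, and $|s_\mu|\leq s_\mu(1,1,1,1)\prod_j|\alpha_j|^{\mu_j}$. For $i\geq1$ it follows that
\begin{equation}\label{schur}
s_{(i,i)},\ s_{(i,i,1)}\ll i^{O(1)}p^{i/2},\qquad s_{(i,i,1,1)}\ll i^{O(1)}p^{(i-1)/2}.
\end{equation}
Put
$$E(Y)=\prod_{j=1}^4(1-\alpha_jY)=1-e_1Y+e_2Y^2-e_3Y^3+e_4Y^4,$$
so that $e_1,e_2,e_3\ll p^{1/2}$ and $|e_4|=1$. Pieri's rule gives
$$s_{(l+i,i)}=s_{(l)}s_{(i,i)}-s_{(l-1)}s_{(i,i,1)}+s_{(l-2)}s_{(i,i,1,1)}\qquad(i\geq1),$$
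where $s_{(l)}=0$ for $l<0$. Hence $P_i(Y):=E(Y)\sum_lA(p^l,p^i)Y^l$ satisfies
\begin{equation}\label{Pi}
P_0(Y)=1,\qquad P_i(Y)=s_{(i,i)}-s_{(i,i,1)}Y+s_{(i,i,1,1)}Y^2\quad(i\geq1).
\end{equation}
We also need Littlewood's identity (cf.\ \cite[Section 2]{JS2})
\begin{equation}\label{littlewood}
\sum_{i\geq0}s_{(i,i)}Z^i=(1-e_4Z^2)\prod_{j<j'}(1-\alpha_j\alpha_{j'}Z)^{-1}.
\end{equation}

\subsection{Automorphic functions on $\SL(2)$}
Let $G=\SL_2(\R)$, with a fixed Haar measure. Put $\mathbf n(x)=\sm1x01$ and $\mathbf a(y)=\diag(y^{1/2},y^{-1/2})$. For $N\mid L$ let $\Gamma(L,N)=\Gamma_0(L)\cap\Gamma_1(N)$. For a smooth function $\phi$ on $\Gamma(L,N)\backslash G$ we write
$$\widehat\phi(c;y)=\int_0^1\phi(\mathbf n(x)\mathbf a(y))e(-cx)\,dx.$$
Let $\|\phi\|_*^2$ be the sum of $\int_{\Gamma(L,N)\backslash G}|D\phi|^2$ over the monomials $D$ of degree at most $2$ in a fixed basis of the Lie algebra. We do not divide by the volume.

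\begin{lemma}\label{hecke}
For $c\geq1$ with $(c,L)=1$ we have
$$\widehat\phi(c;1/c)\ll\tau(c)c^{\theta-1/2}\|\phi\|_*$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
The Hecke operator is
$$T_c\phi(g)=c^{-1/2}\sum_{de=c}\ \sum_{h\md e}\phi\big(\sigma_d\,c^{-1/2}\sm dh0e g\big),$$
where $\sigma_d\in\SL_2(\Z)$ is congruent to $\diag(\bar d,d)$ modulo $L$. For $g=\mathbf n(x)$ the sum over $h$ has period $1/d$ in $x$. So only $d=1$ contributes to the first Fourier coefficient, and
\begin{equation}\label{Tc}
\widehat{T_c\phi}(1;1)=c^{1/2}\,\widehat\phi(c;1/c).
\end{equation}
We may subtract from $\phi$ its mean value. On the orthogonal complement of the constants $T_c$ has norm at most $\tau(c)c^\theta$, and it commutes with right translations. Thus $\|T_c\phi\|_*\leq\tau(c)c^\theta\|\phi\|_*$. A fixed compact neighbourhood of $\{\mathbf n(x):0\leq x\leq1\}$ meets every $\SL_2(\Z)$-orbit in $O(1)$ points. Hence the Sobolev inequality in dimension $3$ bounds \eqref{Tc} by $O(\|T_c\phi\|_*)$.
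\end{proof}

\subsection{Character sums}
For $(c,NH(\kappa))=1$ we define
\begin{align*}
\cK(c,\kappa)&=\sum_{mr=c}\sum_{n\neq0}\frac{A(n,m)}{|n|^{1/2}}S(n,\kappa;r)V\Big(\frac{\kappa n}{r^2}\Big),\\
\cG(c,\kappa)&=\sum_{n\neq0}\frac{A(n,1)}{|n|^{1/2}}S(n,\kappa;c)V\Big(\frac{\kappa n}{c^2}\Big),\\
\cM(c,\kappa)&=\frac{c}{\varphi(c)}\sideset{}{^*}\sum_{\chi\md c}\overline{\epsilon(\chi)}^{\,2}\sum_{n\neq0}\frac{A(n,1)\chi(\kappa n)}{|n|^{1/2}}V\Big(\frac{\kappa n}{c^2}\Big),
\end{align*}
where the star restricts the sum to primitive characters. Our exact formula will be for $\cK$, while Theorems \ref{thm1} and \ref{thm3} concern $\cG$ and $\cM$. We now relate the three sums.

Let $F(c,\kappa)$ be any function on such pairs, and let $p\nmid N$. Fix $c'$ coprime to $p$, and write $F_j(\kappa)=F(p^jc',\kappa)$ and $X^lF_0(\kappa)=F_0(p^l\kappa)$. We call an operator $\mathcal U_p$ \emph{tame} if $(\mathcal U_pF)_0=F_0$ and
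\begin{equation}\label{tame}
(\mathcal U_pF)_j=\sum_{0\leq i<j}B_iF_{j-i}+C_j(X)F_0,\qquad C_j(X)=\sum_{|l|\leq2}C_{j,l}X^l
\end{equation}
for $j\geq1$, with coefficients that are independent of $c'$ and $\kappa$ and satisfy, uniformly in $p$,
\begin{equation}\label{tamebounds}
B_i\ll(i+1)^{O(1)}p^{i/2},\qquad C_{j,0}\ll j^{O(1)}p^{j/2},\qquad C_{j,l}\ll j^{O(1)}p^{(j+1)/2-|l|}\quad(l\neq0).
\end{equation}
Such operators at different primes commute. The composition of two tame operators at the same prime is tame, since its coefficients are $\sum_{h\leq i}B_hB'_{i-h}$ and $C_j+\sum_{i<j}B_iC'_{j-i}$.

\begin{lemma}\label{relations}
Each of $\cM$ and $\cG$ has the form $(\prod_{p\nmid N}\mathcal U_p)\cK$ with tame operators $\mathcal U_p$. Moreover, uniformly in $\kappa$,
\begin{equation}\label{trivial}
\cK(c,\kappa)\ll c^{3/2+\varepsilon}.
\end{equation}
\end{lemma}

\begin{proof}
By orthogonality,
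$$S(n,\kappa;r)=\frac1{\varphi(r)}\sum_{\chi\md r}\ \sum_{x\md r}\overline\chi(x)e\Big(\frac{nx}r\Big)\sum_{y\md r}\overline\chi(y)e\Big(\frac{\kappa y}r\Big).$$
Let $\chi$ have conductor $q$, and write $r=qh$. The sum over $y$ vanishes unless $h$ is squarefree and coprime to $q$. The Chinese remainder theorem then gives
\begin{equation}\label{klo}
S(n,\kappa;r)=\sum_{\substack{qh=r\\(q,h)=1}}\frac{\mu(h)S(n,0;h)}{\varphi(h)}\,\frac q{\varphi(q)}\sideset{}{^*}\sum_{\chi\md q}\overline{\epsilon(\chi)}^{\,2}\chi(\kappa h^{-2}n).
\end{equation}
We insert this into $\cK(c,\kappa)$, and note that $\kappa n/r^2=\kappa h^{-2}n/q^2$.

For fixed $q,h,m$ with $qhm=c$, the function $n\mapsto A(n,m)S(n,0;h)\chi(n)$ is the Dirichlet convolution of $A(n)\chi(n)$ with a finitely supported function, which we compute one prime at a time. If $p\mid q$ and $p^i\,\|\,m$, the local factor is the constant $s_{(i,i)}$. If $p\nmid q$, extracting a factor $p$ from $n$ acts on $\cM$ as $Y=p^{-1/2}X$, and a factor $p$ of $h$ acts as $X^{-2}$. Also $S(n,0;p)=p-1$ if $p\mid n$, and $S(n,0;p)=-1$ otherwise. We conclude that $\cK=(\prod_p\mathcal V_p)\cM$, where $\mathcal V_p$ has the form \eqref{tame} with
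\begin{equation}\label{BC}
B_i=s_{(i,i)},\qquad C_j(X)=P_j(Y)+X^{-2}\Big(\frac p{p-1}s_{(j-1,j-1)}E(Y)-P_{j-1}(Y)\Big).
\end{equation}
The two summands of $C_j$ come from $p\nmid h$ and $p\mid h$. The constant term of the bracket is $s_{(j-1,j-1)}/(p-1)$. With \eqref{schur} and \eqref{Pi} this gives \eqref{tamebounds}, so $\mathcal V_p$ is tame.

Keeping only the terms with $m=1$, we see in the same way that $\cG=(\prod_p\mathcal V'_p)\cM$. Here the only non-zero coefficients are $B_0=1$ and $C_1(X)=X^{-2}(\frac p{p-1}E(Y)-1)$, so $\mathcal V_p'$ is tame as well.

Let $\sum\beta_iZ^i$ be the reciprocal of \eqref{littlewood}. Then $\beta_i\ll p^{i/2}$. The inverse of $\mathcal V_p$ is given by
$$(\mathcal V_p^{-1}F)_j=\sum_{0\leq i<j}\beta_iF_{j-i}-\sum_{0\leq i<j}\beta_iC_{j-i}(X)F_0\qquad(j\geq1),$$
with $C_j$ as in \eqref{BC}, and is therefore tame. This proves the first assertion.

The approximate functional equation \cite[Theorem 5.3]{IK}, orthogonality of characters and the Rankin--Selberg bound give
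$$\sideset{}{^*}\sum_{\chi\md q}|L(\tfrac12+it,\pi\times\chi)|^2\ll q^{2+\varepsilon}(1+|t|)^{O(1)}.$$
By Mellin inversion on the critical line and Cauchy's inequality, $\cM(q,\kappa)\ll q^{3/2+\varepsilon}$ uniformly in $\kappa$. Now \eqref{trivial} follows from $\cK=(\prod_p\mathcal V_p)\cM$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We fix $V$ and $\omega$, choose $W$ by Lemma \ref{vector}, and let $\Phi$ be the associated cusp form. It is important that $\Phi$ depends neither on $c$ nor on $\kappa$.

\subsection{The Shalika coefficient}
For $g_1,g_2\in\GL_2(\R)$ let $\iota(g_1,g_2)\in\GL_4(\R)$ have $g_1$ in the rows and columns $1,3$ and $g_2$ in the rows and columns $2,4$. For $X=(X_{ij})\in M_2(\R)$ put
$$\nu(X)=I+X_{11}E_{12}+X_{12}E_{14}+X_{21}E_{32}+X_{22}E_{34}.$$
These matrices form an abelian group, and conjugation by $\iota(g_1,g_2)$ sends $\nu(X)$ to $\nu(g_1Xg_2^{-1})$. For $T\in M_2(\Z)$ define
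$$\Phi_T(g)=\int_{M_2(\Z)\backslash M_2(\R)}\Phi(\nu(X)g)e(-\tr TX)\,dX.$$
A change of variables shows that
\begin{equation}\label{equiv}
\Phi_T(\iota(\gamma_1,\gamma_2)g)=\Phi_{\gamma_2^{-1}T\gamma_1}(g),\qquad(\gamma_1,\gamma_2)\in\SL_2(\Z)\times\Gamma_1(N).
\end{equation}

For $\kappa=a/b$ put
$$T=\diag(a,b),\qquad\delta=\diag(b,1),\qquad\Gamma_\kappa=\Gamma([aN,b],N).$$
The stabilizer of $T$ in $G\times G$ consists of the pairs
\begin{equation}\label{stab}
\big(\delta\gamma\delta^{-1},\,T\delta\gamma(T\delta)^{-1}\big)=\left(\begin{pmatrix}\gamma_{11}&b\gamma_{12}\\ \gamma_{21}/b&\gamma_{22}\end{pmatrix},\begin{pmatrix}\gamma_{11}&a\gamma_{12}\\ \gamma_{21}/a&\gamma_{22}\end{pmatrix}\right),\qquad\gamma\in G.
\end{equation}
Since $(a,b)=1$, such a pair lies in $\SL_2(\Z)\times\Gamma_1(N)$ if and only if $\gamma\in\Gamma_\kappa$. Hence
$$\cS_\kappa(g)=\cS_\kappa[\Phi](g):=\Phi_T(\iota(\delta g,T\delta g))$$
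is a smooth function on $\Gamma_\kappa\backslash G$. Right translation of $\cS_\kappa$ by $g'$ corresponds to right translation of $\Phi$ by $\iota(g',g')$. So each right derivative of $\cS_\kappa[\Phi]$ equals $\cS_\kappa[D\Phi]$ for a right derivative $D\Phi$ that does not depend on $\kappa$. In particular, $\cS_\kappa$ and its derivatives are bounded.

\subsection{The Fourier expansion of $\cS_\kappa$}
The following identity is the heart of the paper.

\begin{lemma}\label{key}
Let $c$ be a non-zero integer coprime to $abN$, and let $y>0$. Then
$$\widehat{\cS_\kappa}(c;y)=\begin{cases}\dfrac{\omega(cy)}{abc}\,\cK(c,\kappa),&c>0,\\[2mm]0,&c<0.\end{cases}$$
\end{lemma}

\begin{proof}
\emph{Step 1: exchange of roots.} Let $\mathcal H=\{u\in U_4:u_{23}=0\}$. For a column $\xi\in\Z^2$ and a row $\xi'\in\Z^2$ put
$$\psi_{\xi,\xi'}(u)=e\big((u_{12},u_{13})\xi+\xi'(u_{24},u_{34})^{\top}\big),\qquad\Phi^{\xi,\xi'}(g)=\int_{\mathcal H(\Z)\backslash\mathcal H(\R)}\Phi(ug)\overline{\psi_{\xi,\xi'}(u)}\,du.$$
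We use the notation $\psi_{\xi,\xi'}$ also for real vectors. In Steps 1 and 2 we embed $G$ in the rows and columns $2,3$. It normalizes $\mathcal H(\R)$, and $\psi_{\xi,\xi'}(huh^{-1})=\psi_{h^{-1}\xi,\xi'h}(u)$. Hence for $h\in G$, $u\in\mathcal H(\R)$ and $\gamma\in\SL_2(\Z)$ we have
\begin{equation}\label{heis}
\Phi^{\xi,\xi'}(hug)=\psi_{h^{-1}\xi,\xi'h}(u)\Phi^{\xi,\xi'}(hg),\qquad\Phi^{\xi,\xi'}(\gamma g)=\Phi^{\gamma^{-1}\xi,\xi'\gamma}(g).
\end{equation}

In the definition of $\Phi_T$ we first integrate over the positions $12$, $14$, $34$. These form a normal subgroup of $\mathcal H$, and we expand the result into a Fourier series in the remaining coordinates $u_{13},u_{24}$. This gives
\begin{equation}\label{expand}
\Phi_T(g)=\sum_{j_1,j_2\in\Z}\int_0^1\Phi^{\xi,\xi'}(x_{32}(z)g)\,dz,\qquad\xi=(a,j_1)^\top,\quad\xi'=(j_2,b).
\end{equation}
Since $\Phi$ is smooth, the series converges absolutely and locally uniformly. For $h=x_{32}(z)$ we have
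\begin{equation}\label{action}
h^{-1}\xi=(a,j_1-az)^\top,\qquad\xi'h=(j_2+bz,b).
\end{equation}

By \eqref{stab} and the invariance under scalars,
$$\cS_\kappa(\mathbf n(x)\mathbf a(y))=\Phi_T\big(x_{13}(bx)x_{24}(ax)g_y\big),\qquad g_y=\diag(by,aby,1,b).$$
By \eqref{heis} and \eqref{action}, the term $(j_1,j_2)$ of \eqref{expand} depends on $x$ only through the factor
$$e\big(bx(j_1-az)+ax(j_2+bz)\big)=e\big((bj_1+aj_2)x\big).$$
So $\widehat{\cS_\kappa}(c;y)$ is the sum of the terms with $bj_1+aj_2=c$. The solutions of this equation form one orbit under \eqref{action} with $z\in\Z$. Fix one solution. The second formula in \eqref{heis} unfolds the integral, and
\begin{equation}\label{step1}
\widehat{\cS_\kappa}(c;y)=\int_\R\Phi^{\xi,\xi'}(x_{32}(z)g_y)\,dz.
\end{equation}

\emph{Step 2: reduction to $\xi'=(0,1)$.} As $(c,b)=1$, we have $(j_2,b)=1$. Choose $\gamma=\sm{v_1}{v_2}{j_2}{b}\in\SL_2(\Z)$. Then $\xi'\gamma^{-1}=(0,1)$ and $\gamma\xi=(k,c)^\top$, where $k=v_1a+v_2j_1$ satisfies $bk=a+v_2c$. Thus
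$$k\equiv\kappa\md c,\qquad t:=\frac{v_2}b=\frac{k-\kappa}c.$$
We have $\gamma x_{32}(-j_2/b)=x_{23}(t)\diag(1,1/b,b,1)$, and therefore
$$\gamma\,x_{32}(z-j_2/b)\,g_y=b\cdot x_{23}(t)\diag(y,\kappa y,1,1)\,x_{32}(abyz).$$
By \eqref{heis} and \eqref{step1} we obtain
\begin{equation}\label{step2}
\widehat{\cS_\kappa}(c;y)=\frac1{aby}\int_\R\Phi^{(k,c)^\top,(0,1)}\big(x_{23}(t)\diag(y,\kappa y,1,1)x_{32}(z)\big)\,dz.
\end{equation}

\emph{Step 3: Kloosterman sums.} From now on $G$ is embedded in the upper left corner. Let
\begin{align*}
\phi(g)&=\int_{[0,1]^3}\Phi\big(x_{14}(u_1)x_{24}(u_2)x_{34}(u_3)g\big)e(-u_3)\,du_1\,du_2\,du_3,\\
\phi_{(c,d)}(g)&=\int_{[0,1]^2}\phi\big(x_{13}(u_1)x_{23}(u_2)g\big)e(-cu_1-du_2)\,du_1\,du_2.
\end{align*}
Then $\phi_{(0,m)}(\gamma g)=\phi_{(0,m)\gamma}(g)$ for $\gamma\in\SL_2(\Z)$. By \eqref{whit}, for $m\geq1$,
\begin{equation}\label{phi0m}
\phi_{(0,m)}(g)=\sum_{n\neq0}\frac{A(n,m)}{|n|^{3/2}m^2}W(\diag(nm,m,1,1)g).
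\end{equation}
We expand in the position $23$ and use $x_{12}(u)x_{23}(t)=x_{13}(ut)x_{23}(t)x_{12}(u)$. Since $ct=k-\kappa$, this gives
\begin{equation}\label{step3}
\begin{split}
\Phi^{(k,c)^\top,(0,1)}(x_{23}(t)g)&=\sum_{d\in\Z}\int_0^1\phi_{(c,d)}\big(x_{12}(u)x_{23}(t)g\big)e(-ku)\,du\\
&=\sum_{d\in\Z}e\Big(\frac{kd}c\Big)\int_0^1\phi_{(c,d)}(x_{12}(u)g)\,e\Big(-\kappa\Big(u+\frac dc\Big)\Big)du.
\end{split}
\end{equation}
Write $(c,d)=m(r,d_0)$ with $m\geq1$ and $r,d_0$ coprime. A matrix in $\SL_2(\Z)$ with bottom row $(r,d_0)$ has the form
$$x_{12}(\overline{d_0}/r)\diag(1/r,r,1,1)\,w\,x_{12}(d_0/r),\qquad d_0\overline{d_0}\equiv1\md r.$$
We insert this and \eqref{phi0m} into \eqref{step3}. The sum over $d_0$ in a fixed class modulo $r$ unfolds the $u$-integral, and \eqref{step3} becomes
$$\sum_{\substack{mr=c\\m\geq1}}\sum_{n\neq0}\frac{A(n,m)}{|n|^{3/2}m^2}\sideset{}{^*}\sum_{d_0\md r}e\Big(\frac{n\overline{d_0}+kd_0}r\Big)\int_\R W\Big(\diag\Big(\frac{nm}r,c,1,1\Big)w\,x_{12}(u)g\Big)e(-\kappa u)\,du.$$

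\emph{Step 4: the test vector.} For $g=\diag(y,\kappa y,1,1)x_{32}(z)$ the argument of $W$ is
$$\diag(\lambda\alpha,\lambda,1,1)\,w\,x_{12}(\kappa u)x_{32}(z),\qquad\lambda=cy,\quad\alpha=\kappa n/r^2.$$
By \eqref{Wchoice} only finitely many $n$ and a compact set of $(u,z)$ contribute, which justifies the rearrangements in Step 3. If $c<0$, then $\omega(\lambda)=0$ and every term vanishes. If $c>0$, the sum over $d_0$ is $S(n,\kappa;r)$, and the integral over $u$ and $z$ equals
$$\frac1\kappa\,\lambda\omega(\lambda)|\alpha|V(\alpha)=\frac{ym^2|n|}c\,\omega(cy)V\Big(\frac{\kappa n}{r^2}\Big).$$
Substituting this into \eqref{step2} proves the lemma.
\end{proof}

\subsection{The norm of $\cS_\kappa$}
For fixed $\kappa$ the boundedness of $\Phi$ would suffice. To pass from $\cK$ to $\cG$ and $\cM$ for composite moduli, we need uniformity in $\kappa$.

\begin{lemma}\label{norm}
Let $H\geq1$, and let $\mathcal R$ be a set of positive rationals with pairwise distinct heights in $[H,2H]$. Then $\sum_{\kappa\in\mathcal R}\|\cS_\kappa\|_*^2\ll1$.
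\end{lemma}

\begin{proof}
Let $\Psi$ be any right derivative of $\Phi$. By Parseval's identity,
$$\sum_{T\in M_2(\Z)}|\Psi_T(\iota(g_1,sg_2))|^2\leq\|\Psi\|_\infty^2\qquad(g_1,g_2\in G,\ s>0).$$
We integrate over $(g_1,g_2)\in(\SL_2(\Z)\times\Gamma_1(N))\backslash G^2$, and over $H/2\leq s^2\leq4H$ with respect to $ds/s$. The total measure is $O(1)$. The matrices $T=\diag(a,b)$ with $a/b\in\mathcal R$ have distinct determinants, so they lie in distinct orbits under \eqref{equiv}. We keep these orbits and unfold each to an integral modulo its stabilizer.

Now substitute $g_1=b^{-1/2}\delta g$ and $sg_2=Tg_1h$. These are left translations and preserve the Haar measures. The stabilizer \eqref{stab} acts by $g\mapsto\gamma g$ with $\gamma\in\Gamma_\kappa$, and it fixes $h$. Since $\det h=s^2/(ab)$, the range of $h$ contains a fixed compact neighbourhood $\mathcal O$ of the identity in $\GL_2(\R)$. Writing $\Psi^h$ for the right translate of $\Psi$ by $\iota(1,h)$, we obtain
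$$\sum_{\kappa\in\mathcal R}\int_{\Gamma_\kappa\backslash G}\int_{\mathcal O}|\cS_\kappa[\Psi^h](g)|^2\,dh\,dg\ll\|\Psi\|_\infty^2.$$
Differentiating in $h$ on the right replaces $\Psi$ by another derivative of $\Phi$. The Sobolev inequality on $\mathcal O$, applied at $h=1$ for each $\kappa$ and $g$, therefore gives
$$\sum_{\kappa\in\mathcal R}\int_{\Gamma_\kappa\backslash G}|\cS_\kappa[\Psi](g)|^2dg\ll_\Psi1.$$
The derivatives of $\cS_\kappa$ have the form $\cS_\kappa[\Psi]$, and the lemma follows.
\end{proof}

\subsection{Completion of the proof}
Take $\omega(1)=1$. Lemmas \ref{hecke} and \ref{key} give
\begin{equation}\label{Kbound0}
\cK(c,\kappa)=H(\kappa)\,c\,\widehat{\cS_\kappa}(c;1/c)\ll H(\kappa)c^{1/2+\theta+\varepsilon}\|\cS_\kappa\|_*.
\end{equation}
By Lemma \ref{norm} with a single $\kappa$,
\begin{equation}\label{Kbound}
\cK(c,\kappa)\ll H(\kappa)c^{1/2+\theta+\varepsilon}.
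\end{equation}

Let $F$ be $\cG$ or $\cM$. By Lemma \ref{relations} and \eqref{tamebounds}, $F(c,\kappa)$ is a sum of $O(c^\varepsilon)$ terms
\begin{equation}\label{terms}
\beta\,\cK(c/d,\kappa\kappa'),\qquad\beta\ll c^\varepsilon\frac{(df)^{1/2}}{H(\kappa')}.
\end{equation}
Here $f\mid d\mid c$, the number $f$ is squarefree and coprime to $c/d$, and $\kappa'=\prod_{p\mid f}p^{l_p}$ with $1\leq|l_p|\leq2$. In particular, $H(\kappa')\geq f$ and $H(\kappa\kappa')=H(\kappa)H(\kappa')$. We estimate \eqref{terms} once by \eqref{Kbound} and once by \eqref{trivial}. As $d\geq f$, it is
$$\ll H(\kappa)c^{1/2+\varepsilon}\min\big(f^{1/2}(c/f)^\theta,\ cf^{-3/2}\big)\leq H(\kappa)c^{\frac12+\frac{1+\theta}{4-2\theta}+\varepsilon}.$$
In the last step we took the geometric mean with weight $3/(4-2\theta)$ on the first entry. For $\theta\leq7/64$ the exponent is at most $96/121+\varepsilon$, and $96/121<4/5$. Thus
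\begin{equation}\label{all}
F(c,\kappa)\ll H(\kappa)c^{4/5}.
\end{equation}

Now let $c=p^j$. If $f>1$ in \eqref{terms}, then $d=c$, and by \eqref{trivial} the term is $O(c^{1/2+\varepsilon})$. Hence
\begin{equation}\label{pp}
F(p^j,\kappa)\ll c^\varepsilon\Big(c^{1/2}+\sum_{0\leq i<j}p^{i/2}|\cK(p^{j-i},\kappa)|\Big)\ll H(\kappa)c^{1/2+\theta+\varepsilon}.
\end{equation}

The sum in Theorem \ref{thm1} equals $c\,\cG(c,1)$, formed with the weight $|\alpha|^{1/2}V(\pm\alpha)$. So the theorem follows from \eqref{all} and \eqref{pp}. \qed

\section{Proof of Theorem \ref{thm2}}

Let $N=1$ and $\cS=\cS_1$. This is a bounded function on $\SL_2(\Z)\backslash G$ with bounded derivatives. Lemma \ref{key} now applies to every $c\neq0$ and gives
\begin{equation}\label{fourier}
\cS(\mathbf n(x)\mathbf a(y))=\widehat\cS(0;y)+\sum_{c\geq1}\frac{\cK(c)}c\,\omega(cy)e(cx).
\end{equation}
Taking $y=1/C$, and $\lambda\omega(\lambda)$ in place of $\omega(\lambda)$, we obtain \eqref{wilton}.

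From now on let $0\leq\omega\leq1$ be supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. By Parseval's identity,
$$\sum_{c\geq1}\frac{|\cK(c)|^2}{c^2}\omega(cy)^2=\int_0^1|\cS(\mathbf n(x)\mathbf a(y))|^2dx-|\widehat\cS(0;y)|^2.$$
Long closed horocycles equidistribute in $\SL_2(\Z)\backslash G$, see \cite{Sa}. So as $y\to0$, the right-hand side tends to the variance of $\cS$ for the invariant probability measure. If $\cK$ is not identically zero, then $\cS$ is not constant by \eqref{fourier}, and the variance is positive. This gives the lower bound in \eqref{meansq}, and dyadic summation gives the upper bound.

It remains to prove \eqref{spectral}. Put $\ell(\phi)=\widehat\phi(1;1)$. By \eqref{Tc} and \eqref{fourier},
$$\cK(c)=c^{1/2}\ell(T_c\cS).$$
Let $\Delta=1-\sum X_i^2$ for a basis $X_1,X_2,X_3$ of the Lie algebra of $G$. This operator is elliptic and at least $1$ on $L^2(\SL_2(\Z)\backslash G)$. By local elliptic regularity and the Sobolev inequality, $\ell(\phi)\ll\|\Delta\phi\|_2$ for smooth vectors $\phi$. So there is $\psi\in L^2$ with $\ell(\phi)=\langle\Delta\phi,\psi\rangle$. Since $\ell(1)=0$, the function $\psi$ is orthogonal to the constants. Hence
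\begin{equation}\label{inner}
\cK(c)=c^{1/2}\langle T_c\Delta\cS,\psi\rangle.
\end{equation}

The orthogonal complement of the constants decomposes as $\bigoplus_f\mathcal E_f\oplus\int_0^\infty\mathcal E_t\,dt$. The operator $T_c$ acts on the cuspidal space $\mathcal E_f$ by $\lambda_f(c)$, and on the Eisenstein space $\mathcal E_t$ by $\sum_{de=c}(d/e)^{it}$. Let $\rho(f)$ and $\rho(t)$ be the inner products of the corresponding components of $\Delta\cS$ and $\psi$. Then \eqref{inner} is \eqref{spectral}. Every power of the Casimir operator maps $\Delta\cS$ into $L^2$, so the decay of $\rho$ follows from Cauchy's inequality. \qed

\begin{remark}
We have $\rho(f)=\sum_\phi\langle\cS,\phi\rangle\ell(\phi)$, where $\phi$ runs over an orthonormal basis of weight vectors in $\mathcal E_f$. Under the isogeny between $\SL(4)$ and ${\rm SO}(6)$, the inner products $\langle\cS,\phi\rangle$ are Bessel periods for ${\rm SO}(6)\times{\rm SO}(3)$. The conjectures of Gan, Gross and Prasad \cite{GGP} and their refinements relate their squares to $L(1/2,\wedge^2\pi\times f)$. For $\tau_4$ this value degenerates to $L(1/2,f)^6$, in agreement with the cubes $L(1/2,f)^3$ in Motohashi's formula. We make no use of this interpretation.
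\end{remark}

\section{Proof of Theorem \ref{thm3}}

Let $V$ be as in the theorem and $\kappa=a/b$. For primitive $\chi$ modulo $q$ with $(q,N)=1$, the function $L(s,\pi\times\chi)=\sum A(n)\chi(n)n^{-s}$ is entire and has polynomial growth in vertical strips. Mellin inversion gives
$$\frac1{2\pi}\int_\R L(\tfrac12+it,\pi\times\chi)\Big(\frac{q^2}\kappa\Big)^{it}\widetilde V(it)\,dt=\sum_{n\geq1}\frac{A(n)\chi(n)}{n^{1/2}}V\Big(\frac{\kappa n}{q^2}\Big).$$
Form $\cM$ with the even weight $\frac12V(|\alpha|)$. The terms $n$ and $-n$ cancel for odd $\chi$ and agree for even $\chi$, so that
$$M(q;a,b)=2\pi\,\frac{\varphi(q)}q\,\cM(q,\kappa).$$
The weight $\frac12\operatorname{sgn}(\alpha)V(|\alpha|)$ selects the odd characters instead. The two individual bounds of the theorem are now \eqref{all} and \eqref{pp}.

There are at most $\tau(h)$ positive rationals of height $h$. So the rationals with height in $[H,2H]$ can be split into $O(H^\varepsilon)$ sets to which Lemma \ref{norm} applies. By \eqref{Kbound0} and dyadic summation,
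$$\sum_{\substack{H(\kappa)\leq H\\(H(\kappa),c)=1}}|\cK(c,\kappa)|^2\ll(cH)^\varepsilon H^2c^{1+2\theta}\qquad\text{for }(c,N)=1.$$
We combine this with the first inequality in \eqref{pp} and Cauchy's inequality to obtain the last assertion of Theorem \ref{thm3}. \qed

\end{document}
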